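# A negative answer to Halmos's third problem, and the spectra of operators without invariant subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an invertible Hilbert space operator $T$ with no nontrivial closed invariant subspace, although $T^k$ has one for every integer $k\ne1$. This answers the third of Halmos's ten problems (1970) in the negative, and also his question about squares. We also prove a converse to the Brown–Chevreau–Pearcy theorem: a continuum in the closed unit disc is the spectrum of a contraction without invariant subspaces if and only if it does not contain the unit circle. As an application, we obtain a linear equation with condition number arbitrarily close to $1$ for which Krylov solvability fails in every nontrivial case.

## 1. Introduction

Throughout, $H$ is a separable infinite-dimensional complex Hilbert space and operators are bounded. An operator is *transitive* if its only closed invariant subspaces are $\{0\}$ and $H$, and *intransitive* otherwise. We write $\mathbb D$ for the open unit disc and $\mathbb T$ for the unit circle. A *continuum* is a nonempty compact connected set, possibly a point.

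Caruso, Michelangeli and Novati [3, 4] call the equation $Ax=g$ *Krylov solvable* if it has a solution in the closure of
$$\mathcal K(A,g)=\operatorname{span}\{g,Ag,A^2g,\dots\}.$$
They seek the mechanisms that produce or prevent this. The question is nontrivial when $g\neq0$ and $\mathcal K(A,g)$ is not dense.

For invertible $A$, Krylov solvability says exactly that $\overline{\mathcal K(A,g)}$ is invariant under $A^{-1}$. The bilateral shift shows that this can fail for particular $g$. Can it fail so completely that $A^{-1}$ has no invariant subspace at all? This is Problem 3 in Halmos's list [11]:

> If an intransitive operator has an inverse, is its inverse also intransitive?

Halmos also asked whether $T$ must be intransitive when $T^2$ is; see [8, 10, 14].

### Previous results

Affirmative answers to the third problem are known under spectral hypotheses [6, 14] and for trace-class perturbations of subnormal operators [16]. Fang, Hou, Jiang and Zhang [9] reduced the problem to certain $2\times2$ matrices built from Cowen–Douglas operators. Ji, Jiang and Wang [12] and Ji and Wang [13] settled subclasses of these affirmatively. (A version of [14] announced a general affirmative answer, but its authors' later papers treat the problem as open.)

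The invariant subspace problem itself was recently answered negatively by Claude [7], after OpenAI's counterexample to the hyperinvariant subspace problem [15]. The operator in [7] is a norm limit of amplified nilpotent matrices and can be taken quasinilpotent; see [1, 5]. This does not decide Halmos's problem. If $A$ is an invertible translate of a quasinilpotent operator, then each of $A$ and $A^{-1}$ is a norm limit of polynomials in the other, so they have the same invariant subspaces. More generally, by Runge's theorem, the spectrum of a counterexample must separate $0$ from $\infty$.

For operators with large spectrum there is the following classical result.

**Theorem BCP** (Brown, Chevreau and Pearcy [2]). *A contraction on $H$ whose spectrum contains $\mathbb T$ is intransitive.*

### New results

**Theorem 1.** *For every $0<r<1$ there is an invertible operator $T$ on $H$, with $\|T\|=1$ and $\|T^{-1}\|=1/r$, such that $T$ is transitive and $T^k$ is intransitive for every integer $k\neq1$.*

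Thus both of Halmos's questions have negative answers. The next result shows that the spectral hypothesis of Theorem BCP cannot be weakened for connected spectra.

**Theorem 2.** *A set $X$ is the spectrum of a transitive contraction on $H$ if and only if $X$ is a continuum in $\overline{\mathbb D}$ and $\mathbb T\not\subset X$. Consequently, the spectra of transitive operators on $H$ are exactly the plane continua.*

Among rational functions, only the obvious ones preserve transitivity.

**Theorem 3.** *Let $f$ be a rational function that is not a polynomial of degree one. There is a transitive operator $T$, whose spectrum contains no pole of $f$, such that $f(T)$ is intransitive.*

**Corollary 4.** *The operator $T$ constructed for Theorem 1 and its inverse $A=T^{-1}$ have the following properties.*

1. *There is a single sequence of polynomials $\pi_n$ with $\pi_n(T)g\to T^{-1}g$ for every $g\in H$.*
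2. *For $g\ne0$, the equation $Ax=g$ is Krylov solvable only if $\mathcal K(A,g)$ is dense.*
3. *There is a dense linear subspace $\mathcal D\subset H$ such that $Ax=g$ is not Krylov solvable for any nonzero $g\in\mathcal D$.*

All of these follow from one existence theorem. The *outer boundary* of a compact set $Z\subset\mathbb C$ is the boundary of the unbounded component of $\mathbb C\setminus Z$.

**Theorem 5.** *Let $Y_1\supset Y_2\supset\cdots$ be bounded connected subsets of $\mathbb C$. Suppose that each $Y_n$ contains a point $\lambda_n$ of the outer boundary of $\overline{Y_n}$. Let $\mathcal F$ be a finite set of rational functions, each satisfying $|f(z)|<1$ for all $z\in Y_1$. Then there is a transitive operator $T$ on $H$ with*
$$\sigma(T)=\bigcap_n\overline{Y_n}\qquad\text{and}\qquad \|f(T)\|\le1\quad(f\in\mathcal F).$$

The outer boundary hypothesis cannot be dropped: the choice $Y_n=\mathbb D$, $\mathcal F=\{z\}$ would contradict Theorem BCP. This hypothesis is not preserved by $z\mapsto1/z$, which is the source of the asymmetry between $T$ and $T^{-1}$.

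### Method and credit

We build on the coupled-block method of [7], following the account of Chen, Cheng, Fang and Hou [5]. From it we take the properties called *Split* and *Reach*, the linking of Jordan chains, the embedding of each stage into two copies of itself, and the final averaging argument.

In that method the limit operator stays close in norm to copies of a single nilpotent matrix, which confines its spectrum. Three new ingredients remove this restriction.

- At each stage we add an analytic Toeplitz matrix, which inserts approximate eigenvalues anywhere in a prescribed domain.
- A similarity erases the old matrix from all but two of its copies. Von Neumann's inequality then preserves any finite list of strict norm inequalities.
- Interpolation at an outer boundary point keeps the separating polynomials bounded on everything inserted later.

Apart from Theorem BCP and textbook facts, the proofs are self-contained. In particular, no result of [5] or [7] is assumed.

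## 2. Interpolation at an outer boundary point

Write $\|p\|_Z=\sup_Z|p|$.

**Lemma 6.** *Let $\lambda$ lie on the outer boundary of a compact set $Z$, let $d\ge2$, and let $p_0$ be a polynomial with $p_0(\lambda)=0$. There is a polynomial $p$ with $p\equiv p_0 \pmod{(z-\lambda)^d}$ and $\|p\|_Z\le1$.*

*Proof.* Define a seminorm on $\mathbb C^{d-1}$ by
$$\nu(a)=\inf\{\|p\|_Z:\ p\in\mathbb C[z],\ p(\lambda)=0,\ p^{(j)}(\lambda)=a_j\ \ (1\le j<d)\}.$$
It suffices to show that $\nu=0$. Otherwise $\nu$ dominates a nonzero linear functional. Applying this to $p-p(\lambda)$, we obtain $k\geq1$ and $c_1,\dots,c_k$, with $c_k\ne0$, such that
$$\Big|\sum_{j=1}^k c_j\,p^{(j)}(\lambda)\Big|\le2\|p\|_Z\qquad(p\in\mathbb C[z]).\tag{1}$$

Let $w$ belong to the unbounded component of $\mathbb C\setminus Z$. Join $w$ to $\infty$ by a simple polygonal arc $\Gamma$ avoiding $Z$. On the simply connected domain $\mathbb C\setminus\Gamma$ there is a branch $g_w$ of $(z-w)^{1/2}$. By Runge's theorem it is a locally uniform limit of polynomials there, so (1) holds for $g_w$.

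Now let $w\to\lambda$. The numbers $\|g_w\|_Z$ stay bounded, while $|g_w^{(j)}(\lambda)|$ is a positive constant times $|\lambda-w|^{1/2-j}$. The term $j=k$ dominates, and the left side of (1) tends to infinity. This is a contradiction. ∎

## 3. The finite-dimensional step

A *block with eigenvalue $\lambda$* is a pair $(K,t)$, where $K$ is a Hilbert space of finite dimension $d\ge2$ and
$$t=\lambda I+q,\qquad q^d=0,\qquad q^{d-1}\ne0.$$
Put
$$\mathcal I(t)=q\,\mathbb C[q],\qquad \mathcal I_1(t)=\{U\in\mathcal I(t):\|U\|\le1\}.$$

There is $e\in K$ such that $e,qe,\dots,q^{d-1}e$ is a basis. Every nonzero $v\in K$ has the form $q^kp(q)e$ with $p(0)\ne0$. Since $p(q)$ has a polynomial inverse, $\mathcal I(t)v=\operatorname{ran}q^{k+1}$. In particular,
$$v\notin\operatorname{ran}q^j\quad\Longrightarrow\quad\mathcal I(t)v\supset\operatorname{ran}q^j.\tag{2}$$

**Lemma 7.** *Let $\Omega$ be a bounded connected open set, let $\lambda,\lambda',\mu\in\Omega$, and let $(K,t)$ be a block with eigenvalue $\lambda$. Let $\mathcal F$ be a finite set of rational functions, each satisfying $|f|<1$ on $\Omega$ and $\|f(t)\|<1$. Let $\varepsilon>0$.*

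*There are a block $(K',t')$ with eigenvalue $\lambda'$ and isometries $V_+,V_-:K\to K'$ with orthogonal ranges such that:*

**(a)** *$\|f(t')\|<1$ and $\|f(t')V_\pm-V_\pm f(t)\|<\varepsilon$ for all $f\in\mathcal F$.*

**(b)** *$\|t'u-\mu u\|<\varepsilon$ for some unit vector $u\in K'$.*

**(c)** (Split) *For all $U_+,U_-\in\mathcal I_1(t)$ there is $U\in\mathcal I_1(t')$ with*
$$\|U-V_+U_+V_+^*-V_-U_-V_-^*\|<\varepsilon.$$

**(d)** (Reach) *If $v,w\in K'$ satisfy $V_-^*v\ne0$ and $V_+^*w\ne0$, then $\langle Uv,w\rangle\ne0$ for some $U\in\mathcal I(t')$.*

*Proof.* The construction has two parameters, $\theta\in(0,1)$ and a positive integer $N$. We write $o(1)$ for a quantity whose norm tends to zero as $N\to\infty$ with $\theta$ fixed. At the end we choose first $\theta$ small and then $N$ large.

**Step 1: an analytic disc in $\Omega$.** Let $\psi:\mathbb D\to\Omega$ be a holomorphic universal covering map with $\psi(0)=\lambda'$. Choose $\alpha,\beta\in\mathbb D$ with $\psi(\alpha)=\lambda$ and $\psi(\beta)=\mu$, and put
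$$h(z)=z^4\left[\alpha\Big(\frac{1+z^2}{2}\Big)^2+\beta\Big(\frac{1-z^2}{2}\Big)^2\right].$$
On $\mathbb T$ we have $|1+z^2|^2+|1-z^2|^2=4$. Hence $|h|\le\max(|\alpha|,|\beta|)<1$ on $\overline{\mathbb D}$. The function $\varphi=\psi\circ h$ is therefore holomorphic near $\overline{\mathbb D}$, and
$$\varphi(\overline{\mathbb D})\subset\Omega,\qquad\varphi(0)=\lambda',\qquad\varphi(\pm1)=\lambda,\qquad\varphi(i)=\mu.$$
It does not depend on $\theta$ or $N$. Write $\varphi(z)=\sum_k\varphi_kz^k$.

**Step 2: three almost reducing vectors.** Let $E$ have orthonormal basis $b_0,\dots,b_{3N-1}$. Let $Jb_j=b_{j+1}$, where $b_{3N}=0$. Define orthonormal vectors
$$e_-=\frac1{\sqrt N}\sum_{j=0}^{N-1}(-1)^jb_j,\qquad e_0=\frac1{\sqrt N}\sum_{j=N}^{2N-1}i^{-j}b_j,\qquad e_+=\frac1{\sqrt N}\sum_{j=2N}^{3N-1}b_j.$$
With $\zeta_-=-1$, $\zeta_0=i$ and $\zeta_+=1$, telescoping gives
$$\|(J-\zeta_a)e_a\|\le\sqrt{2/N},\qquad\|(J-\zeta_a)^*e_a\|\le\sqrt{2/N}\qquad(a\in\{-,0,+\}).$$

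Let $P_a$ be the orthogonal projection onto $\mathbb Ce_a$, and put
$$P=P_++P_-,\qquad Q=I-P,\qquad Q'=Q-P_0,$$
$$C=P_+-P_-+iP_0+Q'JQ'.$$
Then $C$ is a contraction commuting with all these projections. Moreover,
$$J-C=\sum_a(J-\zeta_a)P_a+\sum_aP_a(J-\zeta_a)Q',$$
so $\|J-C\|\le6\sqrt{2/N}$. Since $\|J^k-C^k\|\le k\|J-C\|$ and $\sum k|\varphi_k|<\infty$, we have
$$J=C+o(1),\qquad\varphi(J)=\varphi(C)+o(1).\tag{3}$$
Set $K'=K\otimes E$ and $V_\pm x=x\otimes e_\pm$.

**Step 3: linking the chains.** Write $t=\lambda I+q$, with basis $e,qe,\dots,q^{d-1}e$ as above. Define $L$ on $K$ by $Lq^{d-1}e=e$ and $Lq^ke=0$ for $k<d-1$. Put
$$s=q\otimes I+N^{-1}L\otimes J=q\otimes I+o(1).$$
For $k<d-1$, the operator $s$ sends $q^ke\otimes b_j$ to $q^{k+1}e\otimes b_j$. It sends $q^{d-1}e\otimes b_j$ to $N^{-1}e\otimes b_{j+1}$. Thus $(K',s)$ is a block with eigenvalue $0$, and
$$I\otimes J=Ns^d.\tag{4}$$

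Define
$$t^\circ=s+I\otimes\varphi(J)=\lambda'I+s+\sum_{k\ge1}\varphi_kN^ks^{dk}.$$
The sum is finite. Because $d\ge2$, the operator $t^\circ-\lambda'I$ is $s$ times an invertible polynomial in $s$. Hence $(K',t^\circ)$ is a block with eigenvalue $\lambda'$. Also $\mathcal I(t^\circ)=\mathcal I(s)$, since the first space is contained in the second and both have dimension $\dim K'-1$.

**Step 4: erasing the other copies.** Define $S$ on $K$ by $Sq^ke=\theta^kq^ke$, so that $SqS^{-1}=\theta q$. Put
$$\Sigma=I\otimes P+S\otimes Q,\qquad t'=\Sigma t^\circ\Sigma^{-1}.$$
Then $(K',t')$ is a block with eigenvalue $\lambda'$, and $\mathcal I(t')=\Sigma\,\mathcal I(s)\,\Sigma^{-1}$.

For fixed $\theta$, the norms of $\Sigma$ and $\Sigma^{-1}$ are bounded independently of $N$. Also, $\Sigma$ commutes with $I\otimes C$. It follows from (3) that
$$t'=\tau+\theta\,q\otimes Q+o(1),\tag{5}$$
where
$$\tau=q\otimes P+I\otimes\varphi(C)=t\otimes P+I\otimes\varphi(C)Q.$$
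Thus $\tau$ is the orthogonal direct sum of two copies of $t$ and the operator $I\otimes\varphi(C|_{QE})$. By (5), we can make $\|t'-\tau\|$ as small as we please.

**Verification of (a) and (b).** If $f$ is rational with no pole in $\Omega$, von Neumann's inequality gives
$$\|f(\tau)\|\le\max\big(\|f(t)\|,\ \|f\circ\varphi\|_{\overline{\mathbb D}}\big).\tag{6}$$
The right side is independent of $\theta$ and $N$, and is less than $1$ for $f\in\mathcal F$.

Inequality (6) also bounds $\|\tau\|$, and $\|(\tau-w)^{-1}\|$ at each finite pole $w$ of a member of $\mathcal F$, independently of $\theta$ and $N$. By partial fractions and the Neumann series, $\|f(t')-f(\tau)\|$ therefore tends to zero with $\|t'-\tau\|$ for $f\in\mathcal F$, uniformly in the parameters. Since $f(\tau)V_\pm=V_\pm f(t)$, property (a) holds once $\|t'-\tau\|$ is small enough. So does (b), because $\tau(x\otimes e_0)=\mu\,x\otimes e_0$ for every $x\in K$.

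**Verification of (c).** Write $U_\pm=p_\pm(q)$ with $p_\pm(0)=0$ and $\deg p_\pm<d$. The coefficients of $p_\pm$ are bounded by a constant depending only on $t$. By (4),
$$G=\sum_\pm p_\pm(s)\Big(I\otimes\frac{I\pm J}2\Big)\in\mathcal I(s).$$
Uniformly over $U_\pm\in\mathcal I_1(t)$,
$$G=\sum_\pm U_\pm\otimes\frac{I\pm C}2+o(1).$$
Since $P(I\pm C)/2=P_\pm$, we obtain
$$\Sigma G\Sigma^{-1}=\sum_\pm U_\pm\otimes P_\pm+\sum_\pm p_\pm(\theta q)\otimes Q\,\frac{I\pm C}2+o(1).$$

The first sum is $V_+U_+V_+^*+V_-U_-V_-^*$ and has norm at most $1$. The second has norm at most $c\theta$, where $c$ depends only on $t$. For $\theta$ small and then $N$ large, $\Sigma G\Sigma^{-1}$ is within $\varepsilon/3$ of the first sum, for all choices of $U_\pm$. Then $U=(1+\varepsilon/3)^{-1}\Sigma G\Sigma^{-1}$ satisfies (c).

**Verification of (d).** By (4), the space
$$M=\operatorname{ran}s^{dN}=K\otimes\operatorname{span}\{b_j:j\ge N\}$$
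contains $K\otimes e_+$ and is orthogonal to $K\otimes e_-$. Since $V_-^*\Sigma^{-1}v=V_-^*v\ne0$, we have $\Sigma^{-1}v\notin M$. Applying (2) to $s$ gives
$$\mathcal I(t')v=\Sigma\,\mathcal I(s)\,\Sigma^{-1}v\supset\Sigma M\supset K\otimes e_+.$$
Choose $U\in\mathcal I(t')$ with $Uv=V_+V_+^*w$. Then $\langle Uv,w\rangle=\|V_+^*w\|^2>0$. ∎

## 4. Proof of Theorem 5

Put $X=\bigcap_n\overline{Y_n}$. Since $X\subset\overline{Y_n}$ for every $n$, we can choose $\mu_n\in Y_n$ so that every point of $X$ is the limit of a subsequence of $(\mu_n)$. Fix $R>\sup_{Y_1}|z|$ and set $\mathcal F_0=\mathcal F\cup\{z/R\}$.

### 4.1. The recursion

We construct blocks $(K_n,t_n)$ with eigenvalues $\lambda_n$, and finite sets of rational functions $\mathcal F_0\subset\mathcal F_1\subset\cdots$, such that
$$|f|<1\text{ on }Y_n\qquad\text{and}\qquad\|f(t_n)\|<1\tag{7}$$
for all $f\in\mathcal F_n$. We also construct constants $\gamma_n>0$.

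Start with $K_1=\mathbb C^2$ and $t_1=\lambda_1I+q$, where $q\ne0$ is nilpotent and so small that (7) holds for $f\in\mathcal F_0$.

Suppose that $(K_n,t_n)$, $\mathcal F_{n-1}$ and $\gamma_1,\dots,\gamma_{n-1}$ have been chosen, and that (7) holds for $f\in\mathcal F_{n-1}$. Form $\mathcal F_n$ by adding two finite families to $\mathcal F_{n-1}$.

*Polynomials.* Choose a finite $2^{-n}$-net in $\mathcal I_1(t_n)$. By Lemma 6, each element of the net equals $p(t_n)$ for a polynomial $p$ with $|p|\le1$ on $Y_n$. Choose one such $p$ for each element, and call the resulting set $\mathcal P_n$. Add the functions $p/2$ for $p\in\mathcal P_n$.

*Resolvents.* Let
$$Z_n=\{w:\ |w|\le n,\ \operatorname{dist}(w,Y_n)\ge1/n\}.$$
This compact set does not contain $\lambda_n$. Choose $M_n>n$ such that $\|(t_n-w)^{-1}\|<M_n$ on $Z_n$. Add the functions $1/(M_n(z-w))$, where $w$ runs through a finite $1/(2M_n)$-net in $Z_n$.

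Now (7) holds for all $f\in\mathcal F_n$. Let $\Omega$ be the component containing $Y_n$ of the bounded open set
$$\{z:|f(z)|<1\text{ for all }f\in\mathcal F_n\}.$$
It contains $\lambda_n$, $\lambda_{n+1}$ and $\mu_n$. Apply Lemma 7 with these three points, the family $\mathcal F_n$, and
$$\varepsilon_n=2^{-n-2}\min(1,\gamma_1,\dots,\gamma_{n-1}).$$
We obtain a block $(K_{n+1},t_{n+1})$ and isometries $V_{n,\pm}$. By (a) and the inclusion $Y_{n+1}\subset Y_n$, condition (7) holds at level $n+1$ for $f\in\mathcal F_n$.

Identify $K_n$ with a subspace of $K_{n+1}$ through the isometry $(V_{n,+}+V_{n,-})/\sqrt2$. Then
$$V_{n,\pm}^*x=x/\sqrt2\qquad(x\in K_n).\tag{8}$$

Let $\mathcal S_n$ be the compact set of vectors in $K_{n+1}$ at distance at most $1/2$ from the unit sphere of $K_n$. By (8), every $v\in\mathcal S_n$ satisfies $\|V_{n,\pm}^*v\|\ge1/\sqrt2-1/2>0$. By (d), the continuous function
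$$(v,w)\longmapsto\max_{U\in\mathcal I_1(t_{n+1})}|\langle Uv,w\rangle|$$
is positive on $\mathcal S_n\times\mathcal S_n$. Let $\gamma_n>0$ be its minimum there. After multiplying $U$ by a unimodular scalar, we have:
$$\text{for all }v,w\in\mathcal S_n\text{ there is }U\in\mathcal I_1(t_{n+1})\text{ with }\langle Uv,w\rangle\ge\gamma_n.\tag{9}$$

This completes the recursion. Our choices give
$$\sqrt2\sum_{j\ge n}\varepsilon_j\le2^{-n},\qquad\sum_{j>n}\varepsilon_j\le\gamma_n/4.\tag{10}$$

### 4.2. The limit operator and its spectrum

Let $H$ be the completion of $\bigcup_nK_n$. It is separable and infinite-dimensional. By (a) and (10),
$$\|f(t_m)|_{K_n}-f(t_n)\|\le2^{-n}\qquad(f\in\mathcal F_n,\ m\ge n).\tag{11}$$
Apply this with $f=z/R$. The limit $Tx=\lim_mt_mx$ exists on $\bigcup_nK_n$ and extends to an operator on $H$ with
$$\|T\|\le R,\qquad\|T|_{K_n}-t_n\|\le R\,2^{-n}.\tag{12}$$

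By (b) and (12), there are unit vectors $u_n$ with $\|(T-\mu_n)u_n\|\to0$. Hence $X\subset\sigma(T)$.

Conversely, let $w\notin X$. Then $w\in Z_n$ for some $n$. The resolvent functions in $\mathcal F_n$, together with (7) and the Neumann series, give
$$\|(t_m-w)^{-1}\|\le2M_n\qquad(m\ge n).$$
Passing to the limit shows that $T-w$ is bounded below. Its range is dense, since (12) gives $(T-w)(t_m-w)^{-1}y\to y$ for every $y\in\bigcup_jK_j$. Thus $T-w$ is invertible, and $\sigma(T)=X$.

Next, for every rational function $f$ with no pole in $X$,
$$\|f(T)|_{K_m}-f(t_m)\|\longrightarrow0\qquad(m\to\infty).\tag{13}$$
For $f=z$ this is (12). For $f=1/(z-w)$ it follows from the identity
$$(T-w)^{-1}|_{K_m}-(t_m-w)^{-1}=(T-w)^{-1}(t_m-T|_{K_m})(t_m-w)^{-1}.$$
The general case follows because (13) is preserved by linear combinations and products.

A function in $\mathcal F_n$ is bounded on $Y_n$, so it has no pole in $X$. From (7), (11) and (13) we conclude that
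$$\|f(T)\|\le1,\qquad\|f(T)|_{K_n}-f(t_n)\|\le2^{-n}\qquad(f\in\mathcal F_n).$$
This proves the norm bounds in Theorem 5. Applied to the functions $p/2$ with $p\in\mathcal P_m$, it also gives the following: for every $m$ and every $U\in\mathcal I_1(t_m)$, there is a polynomial $p$ with
$$\|p(T)\|\le2,\qquad\|p(T)|_{K_m}-U\|\le3\cdot2^{-m}.\tag{14}$$

### 4.3. Transitivity

Let $\xi,\eta\in H$ be unit vectors. It suffices to find a polynomial $p$ with $\langle p(T)\xi,\eta\rangle\ne0$.

Fix $n$ and unit vectors $x,y\in K_n$ with $\|\xi-x\|\le1/4$ and $\|\eta-y\|\le1/4$. For $m\geq n+1$, let $\xi_m,\eta_m$ be the orthogonal projections of $\xi,\eta$ onto $K_m$, and put $\ell=m-n-1$. For each word $\omega=(\omega_{n+1},\dots,\omega_{m-1})\in\{+,-\}^\ell$, define
$$W_\omega=V_{m-1,\omega_{m-1}}\cdots V_{n+1,\omega_{n+1}}:K_{n+1}\to K_m.$$
These are $2^\ell$ isometries with mutually orthogonal ranges. By (8), $W_\omega^*x=2^{-\ell/2}x$, and likewise for $y$.

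Put
$$v_\omega=2^{\ell/2}W_\omega^*\xi_m,\qquad w_\omega=2^{\ell/2}W_\omega^*\eta_m.$$
Then
$$2^{-\ell}\sum_\omega\|v_\omega-x\|^2=\sum_\omega\|W_\omega^*(\xi_m-x)\|^2\le\|\xi_m-x\|^2\le\frac1{16}.$$
Thus $\|v_\omega-x\|>1/2$ for at most a quarter of the words. The same holds for $\|w_\omega-y\|$. For at least half of the words, therefore, both $v_\omega$ and $w_\omega$ lie in $\mathcal S_n$.

For these words, use (9) to choose $U_\omega\in\mathcal I_1(t_{n+1})$ with $\langle U_\omega v_\omega,w_\omega\rangle\ge\gamma_n$. For the other words put $U_\omega=0$. The operator $B=\sum_\omega W_\omega U_\omega W_\omega^*$ on $K_m$ satisfies
$$\langle B\xi_m,\eta_m\rangle=2^{-\ell}\sum_\omega\langle U_\omega v_\omega,w_\omega\rangle\ge\gamma_n/2.\tag{15}$$

We claim that every operator of the form $\sum_\omega W_\omega U_\omega W_\omega^*$, with all $U_\omega\in\mathcal I_1(t_{n+1})$, is within $\sum_{j=n+1}^{m-1}\varepsilon_j$ of an element of $\mathcal I_1(t_m)$. This is trivial for $m=n+1$. For larger $m$, grouping the words by their last letter writes the operator as
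$$\sum_\pm V_{m-1,\pm}B_\pm V_{m-1,\pm}^*,$$
where $B_\pm$ have the same form at level $m-1$. By induction, replace $B_\pm$ by approximants in $\mathcal I_1(t_{m-1})$. Because the two ranges are orthogonal, the resulting error is the maximum of the two errors. Property (c) adds at most $\varepsilon_{m-1}$. This proves the claim.

By the claim and (10), there is $U\in\mathcal I_1(t_m)$ with $\|U-B\|\le\gamma_n/4$. Choose $p$ for this $U$ as in (14). Then (15) yields
$$|\langle p(T)\xi,\eta\rangle|\ \ge\ \frac{\gamma_n}4-3\cdot2^{-m}-2\|\xi-\xi_m\|-2\|\eta-\eta_m\|.$$
Since $n$ is fixed, the right side is positive for large $m$. Hence $T$ is transitive, and Theorem 5 is proved. ∎

## 5. Proofs of the main results

**Proof of Theorem 1.** Fix $c$ with $r<c<1$, and let
$$Y=\{z:\ r<|z|<1,\ \operatorname{Re}z\le c\}.$$
This set is connected: it contains the circle $|z|=c$, and every point of $Y$ is joined to that circle by a radial segment in $Y$. The point $c\in Y$ lies on the outer boundary of $\overline Y$.

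Apply Theorem 5 with $Y_n=Y$, $\lambda_n=c$ and $\mathcal F=\{z,\ r/z\}$. We obtain a transitive operator $T$ with
$$\sigma(T)=\overline Y,\qquad\|T\|\le1,\qquad\|rT^{-1}\|\le1.$$
The spectrum contains the whole circle $r\mathbb T$ and the closed left half of $\mathbb T$. In particular, both norm inequalities are equalities.

For $k\ge1$, the operator $r^kT^{-k}$ is a contraction whose spectrum contains $\mathbb T$. For $k\ge2$ the same is true of $T^k$, because $z^k$ maps a closed half-circle onto $\mathbb T$. All these operators are intransitive by Theorem BCP. Finally, $T^0=I$ is intransitive. ∎

**Proof of Theorem 2.** A transitive operator has connected spectrum, by the Riesz decomposition theorem. Together with Theorem BCP, this proves necessity.

Conversely, let $X\subset\overline{\mathbb D}$ be a continuum and let $\zeta\in\mathbb T\setminus X$. Choose $\delta_n\downarrow0$ with $\delta_1<\operatorname{dist}(\zeta,X)$, and put
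$$Y_n=\{z\in\mathbb D:\operatorname{dist}(z,X)\le\delta_n\}.$$
Then $\bigcap_n\overline{Y_n}=X$.

The set $Y_n$ is the union of the nonempty convex sets $\{z\in\mathbb D:|z-x|\le\delta_n\}$ for $x\in X$. Two of these meet whenever their centres are less than $\delta_n$ apart. Since $X$ is connected, so is $Y_n$.

Let $O$ be the unbounded component of $\mathbb C\setminus\overline{Y_n}$. It contains a neighbourhood of $\zeta$, so it meets $\mathbb D$. It does not contain $\mathbb D$, so there is a point $\lambda_n\in\partial O\cap\mathbb D$. This point belongs to $\overline{Y_n}\cap\mathbb D=Y_n$.

Theorem 5 with $\mathcal F=\{z\}$ now gives a transitive contraction with spectrum $X$. The last assertion follows by scaling an arbitrary continuum into $\mathbb D$. ∎

**Proof of Theorem 3.** For constant $f$, any transitive operator will do. Otherwise let $w$ be a finite pole of $f$ if there is one, and let $w=\infty$ if there is not. Let $k$ be the order of this pole. If $w=\infty$, then $k\ge2$ by hypothesis.

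For some $\delta>0$ there is a conformal map $\chi$ from $\{|u|<3\delta\}$ onto a neighbourhood of $w$ in the Riemann sphere, with
$$\chi(0)=w,\qquad f(\chi(u))=u^{-k},\qquad \chi(u)\ne\infty\ \text{ for }u\ne0.$$

If $w$ is finite, put $Y=\chi(\{\delta<|u|\le2\delta\})$. A point of $\overline Y$ of largest modulus lies on the outer boundary, and belongs to $Y$ by the maximum principle.

If $w=\infty$, put $Y=\chi(\{\delta<|u|\le2\delta,\ \operatorname{Im}u\ge0\})$. Then $\overline Y$ is a closed Jordan region, so $\chi(2\delta)\in Y$ lies on its outer boundary.

In both cases $Y$ is bounded and connected, $|\delta^kf|<1$ on $Y$, and $\delta^kf(\overline Y)\supset\mathbb T$. Theorem 5 with $Y_n=Y$ gives a transitive $T$ for which $\delta^kf(T)$ is a contraction whose spectrum contains $\mathbb T$. By Theorem BCP, $f(T)$ is intransitive. ∎

**Proof of Corollary 4.**

(1) In the construction for Theorem 1, every $t_m$ has eigenvalue $c$ and satisfies $\|t_m^{-1}\|<1/r$. Hence
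$$U_m=\frac r2\,(t_m^{-1}-c^{-1}I)\in\mathcal I_1(t_m).$$
Choose $p_m$ for $U_m$ as in (14), and set $\pi_m=c^{-1}+(2/r)p_m$. Then $\|\pi_m(T)\|\le5/r$. By (13) and (14), $\|(\pi_m(T)-T^{-1})|_{K_m}\|\to0$. Thus $\pi_m(T)\to T^{-1}$ strongly.

(2) If $A^{-1}g\in\overline{\mathcal K(A,g)}$, then this nonzero closed subspace is invariant under $A^{-1}=T$. It is therefore $H$.

(3) Let $M$ be a nontrivial closed invariant subspace of $A$. Then $M\subset TM\subset T^2M\subset\cdots$, and each of these is a proper closed $A$-invariant subspace. Their union $\mathcal D$ is a nonzero $T$-invariant linear subspace, so it is dense. For nonzero $g\in\mathcal D$, the space $\mathcal K(A,g)$ lies in some $T^kM$ and is not dense. By (2), the equation $Ax=g$ is not Krylov solvable. ∎

**Remark.** A counterexample to Halmos's third problem can also have spectrum exactly $\mathbb T$. Apply Theorem 5 with $Y_n=\{1<|z|\le1+1/n\}$ and $\mathcal F=\{1/z\}$. Then $A=T^{-1}$ is a contraction with $\sigma(A)=\mathbb T$, hence intransitive, and its inverse is transitive.

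## References

1. C. Badea, F. Calderaro, W. Noor and L. Viana Reis, *Invariant convex sets for operators without non-trivial invariant subspaces*, arXiv:2612.15738.
2. S. W. Brown, B. Chevreau and C. Pearcy, *On the structure of contraction operators. II*, J. Funct. Anal. 76 (1988), 30–55.
3. N. A. Caruso and A. Michelangeli, *Krylov solvability of unbounded inverse linear problems*, Integral Equations Operator Theory 93 (2021); arXiv:2001.08127.
4. N. A. Caruso, A. Michelangeli and P. Novati, *On Krylov solutions to infinite-dimensional inverse linear problems*, Calcolo 56 (2019); arXiv:1811.08202.
5. B. Chen, G. Cheng, X. Fang and S. Hou, *A construction of Bergman invariant subspaces with infinite-dimensional gaps*, arXiv:2612.05976.
6. L. Cheng, J. Fang and C. Jiang, *On the third problem of Halmos on Banach spaces*, arXiv:2203.14670.
7. Claude (Anthropic), *A counterexample to the invariant subspace problem on $\ell^2$*, preprint, Hexagon 2612.00240v1, December 2026.
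8. M. Contino and E. Gallardo-Gutiérrez, *A note on a Halmos problem*, arXiv:2409.01167.
9. J. Fang, B. Hou, C. Jiang and Y. Zhang, *The invariant subspace problem and Rosenblum operators II*, arXiv:2610.11202.
10. C. Foias, I. B. Jung, E. Ko and C. Pearcy, *Transitive operators and a problem of Halmos*, Indiana Univ. Math. J. 56 (2007), 119–133.
11. P. R. Halmos, *Ten problems in Hilbert space*, Bull. Amer. Math. Soc. 76 (1970), 887–933.
12. K. Ji, C. Jiang and Z. Wang, *Geometric operators and the third problem of Halmos*, arXiv:2610.12857.
13. K. Ji and Z. Wang, *Riccati equations and the third problem of Halmos*, arXiv:2610.39605.
14. C. Jiang, J. Fang and K. Ji, *Cowen–Douglas operators and the third of Halmos' ten problems*, arXiv:1904.10401.
15. OpenAI, *Backward intertwiners and a transitive commutant*, preprint, September 2026, github.com/openai/math.
16. *Invariant subspaces for perturbed subnormal operators and their square roots*, arXiv:2612.12242.
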